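\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cory}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{theoA}{Theorem~A}
\newtheorem*{theoB}{Theorem~B}
\newtheorem*{theoC}{Theorem~C}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{obs}[theo]{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\db}{\bar\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\Mo}{\mathfrak M}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Finiteness of limit cycles for quasianalytic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Dulac's finiteness theorem for limit cycles from analytic vector fields to vector fields with isolated singular points in a large family of quasianalytic Denjoy--Carleman classes, which contains all the classes of Denjoy. For hyperbolic polycycles we prove non-accumulation in every quasianalytic Denjoy--Carleman class. With saddle-nodes some restriction is necessary: we construct a quasianalytic vector field, definable in a polynomially bounded o-minimal structure, with infinitely many limit cycles.
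\end{abstract}

\maketitle

\section{Introduction and main definitions}

The first return map of a hyperbolic polycycle of an analytic planar vector field is a \emph{Dulac}, or \emph{almost regular}, germ. It extends holomorphically to a standard quadratic domain, and is therefore determined by its Dulac series \cite{Il85,IY}. This is the first case of the theorem stated by Dulac \cite{Du} and treated in the monographs of \'Ecalle \cite{Ec} and Ilyashenko \cite{Il91}: an analytic vector field on the sphere has finitely many limit cycles. Saddle-nodes make the general case much harder, and Yeung \cite{Ye} has found a gap in the argument of \cite{Il91}.

Marde\v si\'c and Resman \cite{MR1,MR2} classified parabolic Dulac germs and realized their moduli, by Cauchy--Heine integrals, in a class defined by \emph{$\log$-Gevrey} estimates. One of their stated aims was to develop tools for the return maps of non-hyperbolic polycycles. In this paper we study those return maps, and we allow the vector field itself to satisfy only estimates of $\log$-Gevrey type, or weaker ones.

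The proofs of finiteness known to us all use analyticity. This includes the preprint \cite{OAI}, which announces a uniform bound for polynomial fields of given degree, and on which the treatment of generic smooth families in \cite{Gu} rests. An individual smooth field can have infinitely many limit cycles, because there are flat functions. It is natural to ask whether the absence of flat functions is enough. A related question comes from the o-minimal approach to Dulac's problem \cite{DS,KRS}: is it enough that the field be definable in an o-minimal structure?

We show that the answer to both questions is negative in general (Theorem~C). For hyperbolic polycycles, quasianalyticity is enough (Theorem~B). Our main result, Theorem~A, is that it is enough for \emph{all} polycycles under a growth condition which holds in all the classical quasianalytic classes. The proof does not use the analytic finiteness theorem or \cite{OAI}.

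Several ingredients are borrowed. Almost holomorphic extensions are due to Dyn'kin \cite{Dy}. Splitting a saddle-node transition by sectorial coordinates, taken on one side of the real axis, goes back to \cite{EMMR,Il91}. Exponentials are adjoined one at a time, as in \cite{DMM}. Ordered scales, successive coefficients and weighted Cauchy corrections also organize the analytic argument of \cite{OAI}. Step~2 of Lemma~\ref{l:null} is a form of the relative Watson lemma \cite{MaRa}.

The new difficulty is that, for a non-analytic field, the splitting of a saddle-node transition holds only up to an error. This error can be far larger than the displacement along a polycycle with several nested saddle-nodes. We therefore split each transition only at its own scale, and we recover the lost precision by propagating smallness along the real axis.

\subsection{Main definitions}

We write $\log_m$ and $\exp_m$ for iterates, and $c,C$ for positive constants. An estimate containing $N$ is asserted for every $N$.

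\begin{defi}
A \emph{weight} is a nondecreasing log-convex sequence $M=(M_n)_{n\ge0}$ with $M_0=1$. A smooth function $g$ is \emph{of class $C^M$} if locally there are $A,p$ such that
$$|\partial^\nu g|\le A^{|\nu|+1}|\nu|!\,M_{|\nu|+p}\quad\text{for all }\nu.$$
Put $R(n)=M_n^{1/n}$, and $R(L)=R(\lceil L\rceil)$ for real $L\ge1$. The weight is \emph{quasianalytic} if $\sum 1/(nR(n))=\infty$. It is \emph{tame} if it is quasianalytic and, for every $m\geq 1$,
\begin{equation}\label{e:tame}
R(n)=O\big(\log n\cdots\log_{m-1}n\,(\log_m n)^2\big).
\end{equation}
\end{defi}

By the Denjoy--Carleman theorem, $M$ is quasianalytic exactly when $C^M$ contains no nonzero flat germ. The class is closed under differentiation, division by a coordinate, composition, implicit functions and flows \cite{RSW,Ko}. Replacing $M_n$ by $M_{n+p}/M_p$ preserves quasianalyticity and tameness, so for finitely many functions we may assume $p=0$.

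The analytic class is tame. So is every class of Denjoy, given by $R(n)\asymp\log n\cdots\log_m n$. The case $m=1$ is the growth which appears in the $\log$-Gevrey estimates of \cite{MR2}. The right-hand sides of \eqref{e:tame} are not quasianalytic. Hence \eqref{e:tame} is automatic for a quasianalytic weight whose ratio to each of them has a limit in $[0,\infty]$.

A \emph{limit cycle} is an isolated periodic orbit. A \emph{saddle-node} is a singular point of finite multiplicity with exactly one nonzero eigenvalue. Polycycles are assumed to have a return map on one side. A polycycle is \emph{elementary} if its vertices are hyperbolic saddles and saddle-nodes, and \emph{hyperbolic} if they are all hyperbolic saddles.

\section{Main results}

\begin{theoA}[Finiteness in tame classes]
Let $M$ be a tame weight.
\begin{enumerate}
\item The return map $\Delta$ of an elementary polycycle of a $C^M$ vector field belongs to a Hardy field. Either $\Delta=\mathrm{id}$, or there is $p$ such that $|\Delta(z)-z|\ge1/\exp_p(1/z)$ for small $z>0$.
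\item A $C^M$ vector field with isolated singular points on an open subset of the sphere has finitely many limit cycles in each compact set.
\end{enumerate}
\end{theoA}

\begin{theoB}[Hyperbolic polycycles]
Let $M$ be any quasianalytic weight. If the return map of a hyperbolic polycycle of a $C^M$ vector field has the Dulac series of the identity, then it is the identity. In particular, limit cycles do not accumulate on a hyperbolic polycycle.
\end{theoB}

\begin{theoC}[A quasianalytic counterexample]
There are a quasianalytic weight $M$ and a $C^M$ vector field on a planar annulus with finitely many singular points and infinitely many limit cycles in a compact subset. This field is definable in a polynomially bounded o-minimal expansion of the real field.
\end{theoC}

On the scale of Denjoy, Theorem~A is sharp.

\begin{cory}
Let $R(n)\asymp\log n\cdots\log_{m-1}n\,(\log_mn)^s$, with $s\ge0$. Statement $(2)$ of Theorem~A holds in $C^M$ if and only if $s\le1$.
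\end{cory}

\begin{proof}
For $s\le1$ the weight is tame. For $s>1$, sum small multiples of compactly supported functions from a class with exponent in $(1,s)$. This gives $g\in C^M$ with infinitely many simple zeros in $[1,2]$. Take the field $(-y,x)+g(x^2+y^2)(x,y)$.
\end{proof}

\section{Almost holomorphic transition maps}

Put $E(d)=\inf_{n\ge0}M_nd^n$, and let $\E(d)$ denote any quantity bounded by $CE(Cd)^c$. Then $E(d)=O(d^N)$, and
\begin{equation}\label{e:E}
E(d)\le e^{-L}\ \text{ if } d\le\frac1{eR(L)};\qquad E(d)=O\big(\exp(-d^{-N})\big)\ \text{ if $M$ is tame}.
\end{equation}
An estimate holds \emph{with derivatives} if each partial derivative satisfies an estimate of the same form. For a smooth function of a complex variable we write $f'=\partial f$. We use the logarithmic chart $\zeta=-\log z$ on transversals. The results of this section are proved in the Appendix.

\begin{defi}
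A \emph{saddle function} is a smooth function $f$ on a domain
$$\Omega=\{\re\zeta>C,\ |\im\zeta|<e^{c\re\zeta}\},$$
real on the real axis, with the following properties.
\begin{enumerate}
\item $f=O(1)$ and $\db f=\E(|\im\zeta|e^{-2c\re\zeta})$, with derivatives.
\item On the real axis, $f\sim\sum_{\nu>0}p_\nu(\zeta)e^{-\nu\zeta}$, where the exponents tend to infinity. Either all the polynomials $p_\nu$ are constant, or $\nu\in\frac1q\mathbb N$ for an integer $q$ and $\deg p_\nu\le C\nu$.
\end{enumerate}
\end{defi}

The derivative of a saddle function is a saddle function: since all derivatives are bounded, the expansion can be differentiated.

\begin{prop}[Saddles and regular arcs]\label{p:saddle}
Let $M$ be any weight. For suitable $C^M$ transversals, the transition map of a $C^M$ field along a regular arc or past a hyperbolic saddle is $\zeta\mapsto\lambda\zeta+b+f(\zeta)$, with $\lambda>0$, $b\in\mathbb R$ and $f$ a saddle function.
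\end{prop}

\begin{prop}[Saddle-nodes]\label{p:sn}
Let $M$ be tame. For suitable $C^M$ transversals, the transition map past a saddle-node is, according to its direction,
$$\zeta\mapsto\Psi(x)+S(x),\ \ x=e^{-\zeta},\qquad\text{or}\qquad\zeta\mapsto-\log\Psi^{-1}\big(\zeta+S(x)\big),\ \ x=\Psi^{-1}(\zeta).$$
Here $\Psi(x)=x^{-k}(1+\cdots)+\mu\log x$ is real, the series converges, and the following holds.
\begin{enumerate}
\item $S$ is smooth and bounded on a sector $\{|x|<c,\ |\arg x|<c\}$ and real on the real axis. With derivatives, $S=O(|x|^{-C})$ and $\db S=\E(|\im x|)$.
\item There are smooth germs $\phi,\gamma_1,\gamma_2$ at $0\in\mathbb C$ such that, with derivatives,
\begin{equation}\label{e:split}
S(x)=\gamma_1(y)+\phi\big(\Phi(x,\gamma_1(y))\big)+\gamma_2\big(ye^{-\phi(x)}\big)+O\big(\exp(-|x|^{-N})\big).
\end{equation}
Here $y=e^{-\Psi(x)}$, and $\Phi(x,v)=\Psi^{-1}(\Psi(x)+v)=x+O(x^{k+1})$ is holomorphic near $\{0\}\times\mathbb C$.
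\item With derivatives, $\db\gamma_l(y)=O(\exp(-|\log|y||^N))$ and $\db\phi(x)=O(\exp(-c|x|^{-k}))$. In the \emph{good sector} $-\pi/3\le-k\arg x\le4\pi/3$, moreover, $\db\phi=O(\exp(-|x|^{-N}))$ with derivatives.
\end{enumerate}
\end{prop}

We use two maximum principles. Let $\mathbb H=\{\re z\ge0\}$.

\begin{lem}[Phragm\'en--Lindel\"of]\label{l:PL}
Let $B>0$ and $G\in C^1(\mathbb H)$. Suppose that $|G|\le1$, that $|\db G|\le|1+z|^{-3}e^{-B\re z}$, and that $G=O(e^{-Bz})$ on $\mathbb R_+$. Then $|G|\le Ce^{-B\re z}$, with an absolute constant $C$.
\end{lem}

\begin{lem}[Propagation]\label{l:prop}
There is $T\ge10$ with the following property. Put $K=e^{0.7T}$ and $Q=[-1,T+2]+i[-\frac\pi4,\frac{5\pi}4]$. Let $L$ be large, and let $G\in C^1(Q)$ satisfy
$$|G|\le e^L,\qquad|\db G|\le e^{-KL},\qquad|G(0)|\ge e^{-L}.$$
Then $|G|\ge e^{-KL}$ at some point of $[T,T+1]$.
\end{lem}

The next lemma separates the polynomials of a Dulac series from its exponentials.

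\begin{lem}\label{l:newton}
Let $M$ be tame and $f$ a saddle function. On the set where $\eta$ is large, $\re\eta\ge|\eta|^{1/3}$ and $|\zeta|\le|\eta|^2$, there is a smooth function $\tilde f(\zeta,\eta)$ with bounded first derivatives such that $\tilde f(\eta,\eta)=f(\eta)$, $\db\tilde f=O(\exp(-|\eta|^N))$ and, for every $B$,
$$\tilde f(\zeta,\eta)=\sum_{\nu\le B}p_\nu(\zeta)e^{-\nu\eta}+O(e^{-B\re\eta}).$$
\end{lem}

\section{Proof of Theorem~A}

In this section $M$ is tame.

\smallskip
\noindent\emph{Outline of the proof.} We express the displacement in terms of finitely many large quantities $\rho_1\prec\dots\prec\rho_r$ and expand it in powers of $e^{-\rho_r}$. Only the saddle-nodes whose transitions have this size are split by \eqref{e:split}. The coefficients are expressions of lower rank, meaningful up to $O(\exp(-\rho_r^N))$. By induction, each has a leading monomial or is that small.

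If all the coefficients are small, we treat the exponent as an independent variable $s$. We apply Lemma~\ref{l:PL} on a curve along which $s$ fills almost a half-plane while the other quantities stay near the real axis. This bounds the expression by $O(\exp(-\rho_r^N))$ (Lemma~\ref{l:half}). Lemma~\ref{l:null} improves such a bound to the precision required by the next rank or, at the top rank, to exact vanishing.

\subsection{Scales and terms}

The variable is $\xi=t+i\tau$, with $t\to+\infty$. For positive germs, $f\prec g$, $f\preceq g$ and $f\asymp g$ mean $f=o(g)$, $f=O(g)$ and $f\preceq g\preceq f$. Positive germs are always evaluated at $t=\re\xi$.

Put $P_1=\xi$, $P_0=\log\xi$, $P_{-1}=\log_2\xi$, and so on. A \emph{logarithmic monomial} is a finite product of real powers of these functions. Let $\T_0$ be the set of germs $\mathfrak m\,G(\mathfrak m_1,\dots,\mathfrak m_p)$, where $\mathfrak m,\mathfrak m_l$ are logarithmic monomials, $\mathfrak m_l\to0$, and $G$ is holomorphic at $0$. Grouping equal monomials and using Dickson's lemma, one writes every nonzero element with $G(0)\neq0$. So $\T_0$ is a differential field, closed under logarithms, and each nonzero element is equivalent to some $c\,\mathfrak m$ in the sector $|\arg\xi|\le1$.

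\begin{defi}\label{d:terms}
Suppose that $P_l$ is given for $l\le j$, where $j\ge1$, and put $\rho_l=\re P_l(t)$. Let $V_j$ be the set of germs $\sum_{l\le j}\alpha_l\rho_l+O(1)$ on the real axis, where the sum is finite and $\alpha_l\in\mathbb R$. Let $V_j^+$ consist of those with real part $\ge ct$, and let $\Mo_j=\{g>0:\log g\in V_j\}$.

A \emph{precision} is either $W=\infty$, or a germ $W\in\Mo_j$ with $W\succ\rho_j$. The set $\T_j(W)$ of \emph{terms of rank $j$} consists of the finite expressions obtained from $\T_0$ by the following operations. The side conditions refer to the real axis.
\begin{enumerate}
\item[(T1)] $a+b$ and $ab$; $1/a$, if $|a|\in\Mo_j$; $G(a_1,\dots,a_p)$, if the arguments tend to a point where $G$ is holomorphic.
\item[(T2)] $e^a$, if $a\in V_j$; $\log a$, if $\log a\in V_j$.
\item[(T3)] $f(a)$ for a saddle function $f$, if $a\in V_j^+$ and $\im a=O(1/W)$.
\item[(T4)] $S^{(p)}(a)$, if $-\log a\in V_j^+$, $\arg a=O(1/W)$ and $\Psi(a)\in V_j$.
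\item[(T5)] $\phi^{(p)}(a)$, if $-\log a\in V_j^+$, $\arg a\to0$ and $|a|^{-k}\succeq W$.
\end{enumerate}
Here $S,\Psi,\phi,k$ come from Proposition~\ref{p:sn}. If $W=\infty$, then $O(1/W)$ means $0$ and (T5) is excluded. We put $\T_0(W)=\T_0$.

A \emph{scale} is a sequence $(P_l)_{l\le r}$ such that, for $1\le j<r$, the germ $\rho_{j+1}$ is a precision in rank $j$, $P_{j+1}\in\T_j(\rho_{j+1})$, and $\im P_{j+1}(t)\to0$.
\end{defi}

Fix a scale. The chain rule assigns to $F\in\T_j(W)$ a \emph{formal derivative} $F'\in\T_j(W)$. The \emph{defect} of $F$ is $|dF-F'd\xi|$; it bounds $|\db F|$.

Any two elements of $\Mo_j$ are related by $\prec$, $\asymp$ or $\succ$. Hence l'H\^opital's rule can be used in both directions for germs tending to $0$ or $\infty$ whose derivatives lie in $\pm\Mo_j$. For $g\in\Mo_j$ with $g\succeq t$, let $u_g$ be the germ $\rho_l$ such that $\log g\asymp\rho_l$, and put
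$$U(g,\delta)=\{t>1/\delta,\ |\tau|\,u_g'(t)<\delta\}.$$
An estimate holds \emph{on $U(g)$} if it holds on some $U(g,\delta)$. Limits on $U(g)$ are taken as $\delta\to0$. A function is \emph{$g$-negligible} if it is $O(\exp(-g^N))$, on a set independent of $N$.

\begin{prop}\label{p:main}
Every $F\in\T_j(W)$, $1\le j\le r$, is defined on $U(\rho_j)$, and one of the following holds.
\begin{enumerate}
\item[(a)] $F\sim c_F\exp\sum_{l\le j}\alpha_lP_l$ on $U(\rho_j)$, with $c_F\in\mathbb C^*$ and $\alpha_l\in\mathbb R$.
\item[(b)] $F$ is \emph{null}: it is $W$-negligible on $U(W)$ or, if $W=\infty$, it vanishes for large real $\xi$.
\end{enumerate}
\end{prop}

\subsection{The main lemmas}

We prove Proposition~\ref{p:main} by induction. Fix $j\ge1$ and assume the proposition, and all statements of this subsection, in lower ranks. In rank $0$, null means zero. Write $P=P_j$, $\rho=\rho_j$, $u=u_\rho$.

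\begin{lem}\label{l:reg}
Let $l\le j$.
\begin{enumerate}
\item $\rho_l'\in\Mo_j$ and $\rho_{l-1}'\prec\rho_l'$. If $l\ge1$, then $1\preceq\rho_l'\prec\rho_l^2$, and $\rho_l'(t+h)\sim\rho_l'(t)$ for $h=O(1/\rho_l'(t))$.
\item $P_l(\xi)-P_l(t)=i\tau\rho_l'(1+o(1))$ on $U(\rho)$.
\item $R(g^N)\,t^{-2}\prec u_g'$ for all $g\in\Mo_j$ with $g\succeq t$.
\end{enumerate}
\end{lem}

\begin{proof}
For $l\le1$, (1) and (2) are explicit. Let $l\ge2$. The defect of $P_l$ is $\rho_l$-negligible on $U(\rho_l)$, by Remark~\ref{r:defect} in rank $l-1$. Since $\rho_l\to\infty$ and $\im P_l\to0$, the term $P_l'$ satisfies (a) with a positive constant. Thus $\rho_l'\in\Mo_j$, and the comparisons follow by l'H\^opital's rule. The term $1/P_l'$ is bounded. Its derivative is null or satisfies (a), so it tends to $0$. This proves (1). In particular, $U(g)$ shrinks as $g$ grows.

Since $\log\rho_l'=O(\log\rho_l)$, the monomial of $P_l'$ involves only those $P_m$ with $\rho_m\preceq\log\rho_l$. For them, $\tau\rho_m'\to0$ on $U(\rho_l)$. By induction on $l$, $P_l'(\xi)\sim\rho_l'(t)$ there. Vertical integration gives (2).

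For (3), choose $m$ with $\log_mu_g\prec t$. By \eqref{e:tame} and l'H\^opital's rule,
$$u_g'/R(g^N)\succeq-(1/\log_mu_g)'\succ t^{-2}.\qedhere$$
\end{proof}

Suppose that $F$ satisfies (a) and $\log|F(t)|\sim\kappa\rho_l$, with $\kappa\ne0$. By (2), on $U(\rho)$,
\begin{equation}\label{e:arg}
\log|F(\xi)|\sim\kappa\rho_l,\qquad\arg F(\xi)=\arg c_F+(\kappa+o(1))\tau\rho_l'+o(1).
\end{equation}
Likewise, if $\log|F(t)|=O(\log\rho)$, then $F(\xi)\sim F(t)$ on $U(\rho)$.

We now introduce the variable $s$. For $\delta>0$ and a function $A(t)\to\infty$, consider the set of pairs $(\xi,s)$ with
\begin{equation}\label{e:D}
\xi\in U(\rho,\delta),\qquad\re s\ge\max(\rho/12,|s|^{1/2}),\qquad|s|\le\rho^{A(t)}.
\end{equation}
An estimate holds \emph{on $D$} if it holds on one such set. Since $A$ may grow slowly, a $\rho$-negligible function remains so on $D$ after multiplication by $e^{C|s|}$.

\begin{defi}
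A term $F\in\T_j(W)$ is \emph{prepared} if the following two conditions hold.
\begin{enumerate}
\item[(P1)] On $U(\rho)$, $F$ is defined, $F$ and $dF$ are $O(e^{C\rho})$, and the defect is at most
\begin{equation}\label{e:defect}
e^{C\rho}\Big(\E\big(|\tau|t^{-2}+1/W\big)+\sum_w\mathbf e(w)\Big).
\end{equation}
The sum runs over finitely many terms $w$ satisfying (a), with $c_w>0$ and $|w(t)|\succeq W$. Here $\mathbf e(w)=O(e^{-c|w|})$, and $\mathbf e(w)=O(\exp(-|w|^N))$ when $-\pi/3\le\arg w\le4\pi/3$.
\item[(P2)] $F$ has an \emph{unfolding}. This is a smooth function $\tilde F(\xi,s)$ on $D$, with first derivatives $O(e^{C|s|})$, such that $\db\tilde F$ and $\tilde F(\xi,P(\xi))-F(\xi)$ are $\rho$-negligible and, for every $B$,
\begin{equation}\label{e:exp}
\tilde F=\sum_{\beta\le B}F_\beta(\xi)e^{-\beta s}+O(e^{-B\re s})\quad\text{on }D.
\end{equation}
The sum is finite, $\beta$ is real, and the \emph{coefficients} $F_\beta$ lie in $\T_{j-1}(\rho)$.
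\end{enumerate}
\end{defi}

\begin{obs}\label{r:defect}
For $g=\rho$, and for $g=W<\infty$, the quantity \eqref{e:defect} is $g$-negligible on $U(g)$. For the first summand use \eqref{e:E} and Lemma~\ref{l:reg}\,(3). If $\log|w|\asymp\log g$, then $\arg w\to0$ on $U(g)$ by \eqref{e:arg}. Otherwise $|w|\succ g^N$.
\end{obs}

\begin{lem}\label{l:half}
If $F$ is prepared and all its coefficients are null, then $F$ is $\rho$-negligible on the real axis.
\end{lem}

\begin{proof}
We first find a holomorphic substitute $\psi$ for the inverse function $v$ of $u$. If $u=\log t$, take $\psi=\exp$. Otherwise Lemma~\ref{l:reg}\,(1) gives $v'(x+h)\sim v'(x)$ for bounded $h$. Extend $v$ affinely to the left and put
$$\psi(z)=\pi^{-1/2}\int_{\mathbb R}v(x)e^{-(x-z)^2}dx.$$
Then $\psi=v+O(v')$ and $\psi'\asymp v'$ on the real axis, and $|\psi'(z)|\le Cv'(\re z)$ for $|\im z|\le1$. In both cases $(\log\rho\circ\psi)'\asymp1$ on the real axis.

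Let $t_0=\psi(x_0)$ be large and put $\varrho=\rho(t_0)$. For $z\in\mathbb H$ define
$$\xi(z)=\psi\Big(x_0+\eps\log\frac{1+z}4\Big),\qquad s(z)=\varrho\Big(\frac z6+\frac{\sqrt{1+z}}4\Big)+i\im P(t_0).$$
This holomorphic curve passes through $(t_0,P(t_0))$ at $z=3$. For small $\eps$, independent of $t_0$, we have $\xi(z)\in U(\rho,C\eps)$ and
$$\tfrac12\varrho|1+z|^{\eps/C}\le\rho(\re\xi(z))\le2\varrho|1+z|^{1/2},\qquad\tfrac16\varrho|1+z|^{1/2}\le\re s\le|s|\le\varrho|1+z|.$$
In particular, $|s|$ is bounded by a fixed power of $\rho$. So for large $t_0$ the curve lies in a set \eqref{e:D} on which $|\tilde F|\le e^{C\re s}$ and $\db\tilde F$ is negligible.

Put $G(z)=e^{-Cs(z)}\tilde F(\xi(z),s(z))$ and $B=\varrho^N$. For $t_0$ large in terms of $N$, the first two hypotheses of Lemma~\ref{l:PL} hold. As $z\to+\infty$ on the real axis, the curve enters every set \eqref{e:D}, and each $F_\beta(\xi(z))$ decays faster than every exponential of $z$. By \eqref{e:exp}, so does $G$. Lemma~\ref{l:PL} gives $|\tilde F(t_0,P(t_0))|\le C\exp(C\varrho-3\varrho^N)$.
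\end{proof}

\begin{lem}\label{l:null}
If $F$ satisfies \textup{(P1)} and is $\rho$-negligible on the real axis, then $F$ is null.
\end{lem}

\begin{proof}
Suppose that $|F(t_0)|\ge e^{-L_0}$, and put $L_n=K^nL_0$. Lemma~\ref{l:prop} produces a \emph{chain}
$$t_{n+1}\in t_n+h_n[T,T+1],\qquad|F(t_n)|\ge e^{-L_n},$$
provided the step sizes $h_n$ satisfy
\begin{equation}\label{e:step}
|F|\le e^{L_n}\quad\text{and}\quad h_n|\db F|\le e^{-KL_n}\quad\text{on }t_n+h_nQ.
\end{equation}
If $W<\infty$, let $\sigma$ be the multiple of $u_W$ with $\sigma\sim\log W$. In Steps 1 and 2 we assume that $W=\infty$ or $\sigma\succ u$.

\smallskip
\emph{Step 1. For large $t$, $F(t)=0$ if $W=\infty$, and $|F(t)|\le\exp(-e^{\sigma/2})$ otherwise.}
Suppose this fails at a large $t_0$. If $W=\infty$, choose $L_0\ge\rho(t_0)^2$ with $|F(t_0)|\ge e^{-L_0}$. Otherwise take $L_0=e^{\sigma(t_0)/2}$. With $C_1$ large and $\eps$ small, both independent of $t_0$ and $L_0$, put
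\begin{equation}\label{e:h}
h_n=\eps\min\Big(\frac1{u'(t_n)},\ \frac{t_n^2}{R(C_1L_n)}\Big).
\end{equation}

The rectangle $t_n+h_nQ$ lies in $U(\rho,C\eps)$, and $\log\rho$ varies on it by $O(\eps)$. So the inequality $L_n\ge\rho(t_n)^2$ persists along the chain. If $W<\infty$ and $L_n\le e^{\sigma(t_n)/2}$, then $h_n\sigma'(t_n)$ is large, by $\sigma'\succ u'$ and Lemma~\ref{l:reg}\,(3). So this inequality persists too. Since $\sigma'/\sigma\preceq u'$, \eqref{e:arg} shows that $W$ and every $|w|$ exceed $e^{0.8\sigma(t_n)}$ on the rectangle. Now \eqref{e:defect} and \eqref{e:E} give \eqref{e:step}, and the chain is infinite.

Say that a step is of the first or second kind according to the entry which attains the minimum in \eqref{e:h}. As $t_n+h_n\le t_{n+1}\le2t_n$,
\begin{equation}\label{e:second}
\sum_{\text{second kind}}\frac1{R(C_1L_n)}\le\frac1\eps\sum_n\frac{h_n}{t_n^2}<\infty.
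\end{equation}
The sequence $1/R(C_1L_n)$ is nonincreasing, and its sum diverges by quasianalyticity. By Abel summation, there are infinitely many $n$ such that at least half of the first $n$ steps are of the first kind. Each such step increases $u$ by at least a fixed constant. For these $n$ we get $u(t_n)\ge cn$, hence $L_n\le\rho(t_n)^C$. This contradicts $\rho$-negligibility.

\smallskip
\emph{Step 2. Let $W<\infty$ and $\kappa>0$. If $F=O(\exp(-e^{4\kappa\sigma/5}))$ on the real axis, then $F=O(\exp(-e^{\kappa\sigma}))$.}
Otherwise start a chain at a large $t_0$, with $L_0=e^{\kappa\sigma(t_0)}$ and $h_n=1/(\kappa\sigma'(t_n))$. The rectangles lie in the domain of (P1), since $\sigma'\succ u'$. Each step increases $\kappa\sigma$ by an amount between $0.9T$ and $1.2T$, and increases $\log L_n$ by $0.7T$. Thus $\frac12\kappa\sigma(t_n)\le\log L_n\le\kappa\sigma(t_n)$.

Consider a term $w$ in \eqref{e:defect}. If $\lim\log|w|/\sigma\le\kappa$, then $-\pi/3\le\arg w\le4\pi/3$ on the rectangle, by \eqref{e:arg}, and $\mathbf e(w)$ is $W$-negligible. Otherwise $|w|\ge e^{\kappa'\sigma}$ with $\kappa'>\kappa$. The first summand of \eqref{e:defect} is $W$-negligible by Lemma~\ref{l:reg}\,(3). So \eqref{e:step} holds. The infinite chain satisfies $\limsup\log L_n/\sigma(t_n)\le\frac79\kappa<\frac45\kappa$, a contradiction.

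\smallskip
\emph{Step 3.} Let $W<\infty$. Then $F$ is $W$-negligible on the real axis. This is the hypothesis if $\sigma\asymp u$, and follows from Step~1 and repeated use of Step~2 otherwise. On a disc of radius $\delta/\sigma'(t)$ about $t$, we have $W\asymp W(t)$ and $|F|\le e^{C\rho}$, and $\db F$ is $W$-negligible by Remark~\ref{r:defect}. Subtract the Cauchy transform of $\db F$ and apply the two-constants theorem on each half-disc. This shows that $F$ is $W$-negligible on the discs of half the radius.
\end{proof}

\begin{cory}\label{c:dich}
Proposition~\ref{p:main} holds for prepared terms. If $a$ is prepared and $a=O(\rho)$ on the real axis, then
\begin{equation}\label{e:a0}
\tilde a=a_0+O(e^{-c\re s})\ \text{ on }D,\qquad a=a_0+O(e^{-c\rho})\ \text{ on }U(\rho).
\end{equation}
\end{cory}

\begin{proof}
By induction, on $U(\rho)$ each coefficient is either $\rho$-negligible or equivalent to a monomial of size $e^{o(\rho)}$. If $F_\beta$ is the first coefficient which is not null, then
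\begin{equation}\label{e:lead}
\tilde F=F_\beta e^{-\beta s}\big(1+O(e^{-c\re s})\big)\quad\text{on }D,
\end{equation}
and $s=P$ gives (a). If there is no such coefficient, Lemmas~\ref{l:half} and \ref{l:null} give (b). If $a=O(\rho)$, all its coefficients with $\beta<0$ are null, which gives \eqref{e:a0}. A missing coefficient is read as $0$.
\end{proof}

\begin{lem}\label{l:closure}
Every term in $\T_j(W)$ is prepared.
\end{lem}

\begin{proof}
Elements of $\T_0$ are their own unfoldings. We show that (T1) and (T2) preserve preparedness, and that (T3)--(T5) give prepared terms when $a$ and $a'$ are prepared. By the chain rule and induction on expressions, every term and all its formal derivatives are then prepared.

\smallskip
\emph{Condition} (P1). By Corollary~\ref{c:dich} and \eqref{e:arg}, on $U(\rho)$ the arguments stay in the domains of the operations, and the values and derivatives of the operations are $O(e^{C\rho})$. It remains to bound the $\db$-derivative of each operation at its argument.

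In (T3) we have $a\asymp\rho_l$ with $l\ge1$. Thus $|a'(t)|\asymp\rho_l'$, and $|da|\le\rho_l^2$ on $U(\rho)$. Hence $|\im a|\le C/W+|\tau|\rho_l^2$, and
\begin{equation}\label{e:im}
|\im a|\,e^{-c\re a}\le C\big(|\tau|t^{-2}+1/W\big).
\end{equation}
For (T4), apply this to $-\log a$. For (T5), use Proposition~\ref{p:sn}\,(3) with $w=a^{-k}$.

\smallskip
\emph{Condition} (P2). Sums and products are clear. We use the following \emph{substitution rule}. Let $a$ satisfy \eqref{e:a0}. Let $g$ be a function such that $g^{(n)}(a_0)\in\T_{j-1}(\rho)$ for all $n$. Suppose that, within distance $e^{-c\rho}$ of $a_0$, the partial derivatives of $g$ are bounded by $e^{o(\rho)}$ and those of $\db g$ are $\rho$-negligible. Then Taylor's formula shows that $g(\tilde a)$ is an unfolding of $g(a)$. The same holds in several variables, which settles the holomorphic functions in (T1).

For $1/a$ and $\log a$, use \eqref{e:lead}. The unfoldings are $1/\tilde a$ and $\log\tilde a+\beta(s-P)$. The latter begins with the coefficient $\log a_\beta-\beta P$.

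If $a\in V_j$, let $\alpha$ be the coefficient of $\rho$ in $a$, and put
$$a^\sharp=\tilde a+\alpha(s-P)=\alpha s+(a_0-\alpha P)+O(e^{-c\re s}).$$
The term $a_0-\alpha P$ lies in $\T_{j-1}(\rho)\cap V_{j-1}$ and is $o(\rho)$ on $U(\rho)$. So $\exp a^\sharp$ is an unfolding of $e^a$.

Consider (T3). If $\alpha>0$, take $\tilde f(\tilde a,a^\sharp)$ from Lemma~\ref{l:newton}. Each summand $p_\nu(\tilde a)\exp(-\nu a^\sharp)$ has just been expanded. If $\alpha=0$, use the substitution rule. Indeed, $\im a_0=O(1/\rho)$ on the real axis, so the $f^{(n)}(a_0)$ are terms of precision $\rho$. The $\db$-derivatives are negligible by \eqref{e:im}, as in Remark~\ref{r:defect}.

Consider (T5). If $a_0$ is null, replace it by $0$ and use the rule at the origin. Otherwise $a_0\sim a$, and the $\phi^{(n)}(a_0)$ are terms of type (T5), since $W\succ\rho$. The $\db$-derivatives are again negligible as in Remark~\ref{r:defect}.

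Consider (T4). Here $|a|^{-k}\preceq\rho$, so $a_0\sim a$ and $\arg a\to0$ on $U(\rho)$. If $\Psi(a)\in V_{j-1}$, the rule applies as for (T3). Otherwise $|a|^{-k}\asymp\rho$, and we use \eqref{e:split}, differentiated $p$ times. Up to a $\rho$-negligible error, it expresses $S^{(p)}(a)$ through $a$ and $y=e^{-\Psi(a)}$, using (T1) and derivatives of $\gamma_1,\gamma_2,\phi$. The term $y$ has an unfolding by the case (T2). The arguments of the $\gamma_l$ are $O(e^{-c\rho})$, so the rule applies at the origin. Each argument $b$ of $\phi$ is equivalent to $a$, so it lies in the good sector and $|b_0|^{-k}\asymp\rho$. Thus the $\phi^{(n)}(b_0)$ are terms of type (T5) and precision $\rho$, and the rule applies again.

Finally let $j=1$. The conditions involving $V_1^+$ force $\alpha>0$ in (T3), force $a_0=0$ in (T5), and exclude (T4). So all the coefficients do lie in $\T_0$.
\end{proof}

Lemma~\ref{l:closure} and Corollary~\ref{c:dich} complete the proof of Proposition~\ref{p:main}.

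\subsection{Proof of Theorem~A}

A scale can be \emph{enlarged} in two ways. We may substitute $e^\xi$ for $\xi$, which shifts the indices and carries $\T_0$ into $\T_1(\infty)$. Or we may insert a new member after some $P_j$, $j\geq1$, which only weakens the side conditions. In both cases terms remain terms.

\begin{lem}\label{l:enlarge}
If $a\in\T_r(\infty)$ is real on the real axis, the scale can be enlarged so that $a\in V_r$.
\end{lem}

\begin{proof}
We descend on $j$, starting with $j=r$ and $\rho_{r+1}=\infty$, and change $a$ only by elements of $V_r$. Suppose that $a\in\T_j(\rho_{j+1})$, $\im a\to0$ and $a=O(\rho_{j+1})$. If $j<r$, the bounded term $a/P_{j+1}$ has a real limit. Subtracting a multiple of $P_{j+1}$, we get $a=o(\rho_{j+1})$. If $|a|\succ\rho_j$, insert $\pm a$ after $P_j$, and stop. Otherwise $a=O(\rho_j)$ by Proposition~\ref{p:main}. We then replace $a$ by its coefficient $a_0=a+o(1)\in\T_{j-1}(\rho_j)$.

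If we reach $\T_0$, substitute $\exp_p\xi$ for $\xi$, with $p$ so large that $a$ becomes a convergent series in real powers of $\exp_1\xi,\dots,\exp_p\xi$. Continue the descent in the new scale. It now ends with an insertion or with a constant.
\end{proof}

\begin{proof}[Proof of Theorem~A]
(1) Let $\zeta_0=\xi,\zeta_1,\dots,\zeta_n$ be the logarithmic coordinates of the successive intersections of an orbit with the transversals, so that $\zeta_0\mapsto\zeta_n$ is the return map. We show by induction that they all belong to $\T_r(\infty)$ for a suitable scale.

Let $\zeta=\zeta_l$ be a term. After a substitution, $\log\zeta\succeq t$. By Lemma~\ref{l:enlarge} we may assume $\zeta\in V_r^+$. For a transition as in Proposition~\ref{p:saddle}, $\zeta_{l+1}$ is a term by (T3). For the first transition in Proposition~\ref{p:sn}, $x=e^{-\zeta}$ and $\Psi(x)$ are terms. Enlarge the scale so that $\Psi(x)\in V_r$, and use (T4). For the second, the implicit function theorem gives
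$$\Psi^{-1}(\zeta)=\zeta^{-1/k}G(\zeta^{-1/k},\zeta^{-1}\log\zeta),$$
with $G$ holomorphic and $G(0)=1$. So $x=\Psi^{-1}(\zeta)$ is a term, (T4) applies to it, and $\zeta_{l+1}$ is a term.

All polynomials in $e^{\pm\zeta_0}$ and the derivatives of $\Delta$ are now real terms. By Proposition~\ref{p:main}, each is eventually zero or eventually nonzero, so they generate a Hardy field. If $\Delta\ne\mathrm{id}$, then $|e^{-\zeta_n}-e^{-\zeta_0}|\ge e^{-C\rho_r}$. Since $\log\rho_{l+1}=O(\rho_l)$, this gives the lower bound.

(2) A quasianalytic function satisfies a \L ojasiewicz inequality \cite{BM}. So at an isolated singular point the field is bounded below by a power of the distance. By Dumortier's theorem \cite{Dum}, finitely many polar blow-ups then leave only hyperbolic points, saddle-nodes and normally hyperbolic curves of singular points. Blow-ups, and division by powers of the radial coordinate, preserve the class $C^M$.

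Suppose that a compact set contains infinitely many limit cycles. The classical Poincar\'e--Bendixson argument \cite{Il85,IY,Ro} uses only the local phase portraits of these singular points. It shows that a subsequence of the cycles accumulates, after blowing up, on a periodic orbit or on an elementary polycycle. The return map then has infinitely many isolated fixed points accumulating at $0$. For a periodic orbit this contradicts quasianalyticity, since the return map is $C^M$. For a polycycle it contradicts (1).
\end{proof}

\section{Proof of Theorem~B}

Write the return map as $\zeta+F(\zeta)$, with $\zeta=t+i\tau$. If the Dulac series of $F$ is nonzero, then $F$ has no large real zeros. Suppose that the series is zero. By Proposition~\ref{p:saddle} and the chain rule, $F$ is bounded on a domain $\Omega$, and $\db F=\E(|\tau|e^{-2ct})$. In particular, for every integer $m\geq1$,
$$|\db F|\le C\big(CR(m)e^{-ct}\big)^{cm}.$$
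Apply Lemma~\ref{l:PL} in the variable $z$ given by $\zeta=C'(1+\log R(m))+z+(1+z)^{1/4}$, with $C'$ large and $B=c^2m$. With constants independent of $m$, we get
\begin{equation}\label{e:flat}
|F(t)|\le Ce^{-m}\quad\text{for }t\ge C_2(1+\log R(m)).
\end{equation}

Suppose that $F(t_0)\ne0$ for a large $t_0$. Construct the chain of Step~1 of Lemma~\ref{l:null}, with $\rho=t$, $u=\log t$ and $W=\infty$. In this case neither the construction nor \eqref{e:second} uses \eqref{e:tame}. Since $|F(t_n)|\ge e^{-L_n}$, \eqref{e:flat} gives $t_n\le C_2(1+\log R(C_1L_n))$, that is,
$$1/R(C_1L_n)\le e^{1-t_n/C_2}.$$
Each step of the first kind multiplies $t_n$ by at least $1+\eps$. So the sum of $1/R(C_1L_n)$ over these steps converges. Together with \eqref{e:second}, this contradicts quasianalyticity. \hfill$\Box$

\section{Proof of Theorem~C}

We start from a polycycle with two saddle-nodes, as in Ilyashenko's example of a flat displacement \cite{Il85}. The weight will be lacunary, in the manner of Mandelbrojt \cite{Ma}.

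\smallskip
\emph{Step 1. A family of fields.} Consider $Y=(1-x^2)^2\partial_x+xy\,\partial_y$ near the broken line through $(-1,1)$, $(-1,0)$, $(1,0)$, $(1,1)$. Glue flow boxes at its ends by $(x,1)\sim(-x,1)$. This gives an analytic field on an annulus $A$, with a polycycle $\Gamma$ whose return map is the identity. The orbit through $(0,y)$, $y>0$, meets $\{y=1\}$ where
\begin{equation}\label{e:lips}
y=\exp\Big(-\frac{x^2}{2(1-x^2)}\Big).
\end{equation}
Embed $A$ smoothly in the plane. Fix a compact neighborhood $A_0\subset A$ of $\Gamma$, and a compact annulus $A_1\subset A$ containing $A_0$ in its interior.

We may assume that a flow box $(-1,1)\times I$ about $(0,0)$, with coordinates $(\vartheta,y)$ and $Y=\partial_\vartheta$, crosses $A$ from side to side. Let $g$ be a smooth increasing diffeomorphism of $\bar I$ with $g(0)=0$ and $g'(0)=1$. Let $\chi(\vartheta)$ increase smoothly from $0$ near $-1$ to $1$ near $1$. Define $Y_g$ by replacing $Y$ in the box with its image under
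$$(\vartheta,y)\mapsto\big(\vartheta,\ y+\chi(\vartheta)(g(y)-y)\big).$$
Its return map is $g$. Let $\mathcal X$ be the set of fields $h_*Y_g$, where $h$ is a diffeomorphism of $A$ with $h(\Gamma)\subset\operatorname{int}A_0$.

Fields which are analytic in the plane are dense in $\mathcal X$ for each norm $C^k(A_1)$. Indeed, we may approximate $g$ by a polynomial of the same kind. Then $Y_g$ is analytic for the structure on $A$ in which the displayed map is a chart. By the Grauert--Morrey theorem, a diffeomorphism between analytic manifolds can be approximated by analytic diffeomorphisms \cite[Ch.~2, \S5]{Hi}. Apply this to $h$.

\smallskip
\emph{Step 2. Creating cycles.} By \eqref{e:lips} and $g'(0)=1$, the displacement of $Y_g$ on $\{y=1\}$ is flat at $\Gamma$. On an interval of length $\ell$ at distance $\ell$ from $\Gamma$, it can be cancelled by a perturbation of size $O(\ell^N)$ in $C^k$. A further small perturbation creates any given number of hyperbolic cycles. We make both perturbations in a flow box about $\{y=1\}$, away from $\Gamma$, and without changing flight times.

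The orbits through their support form a long flow box which reaches the box of Step~1. Sliding the perturbation along it shows that the perturbed field is $h'_*Y_{g'}$, where $g'=g$ near $0$ and $h'$ is the identity near $\Gamma$. So the perturbed field belongs to $\mathcal X$. By Step~1, for all $k$ and $j$, analytic fields with at least $j$ hyperbolic cycles in $\operatorname{int}A_0$ are dense in $\mathcal X$ for the norm $C^k(A_1)$.

\smallskip
\emph{Step 3. The limit.} Put $k_0=0$. Inductively, choose such a field $X_j$ with at least $j$ cycles. Choose nondecreasing constants $a_j\ge1$ with $\|X_j\|_{C^n(A_1)}+1\le a_j^nn!$ for $n\ge1$. Put $b_j=a_j^{k_{j-1}+1}$, and choose $k_j$ with
$$\sum_{k_{j-1}<n\le k_j}\frac1{nb_j}\ge1.$$
Make all later changes so small that $X_j$ converges in $C^\infty(A_1)$ to a field $X$ which has at least $j$ hyperbolic cycles in $A_0$ and satisfies $\|X-X_j\|_{C^{k_j}(A_1)}\le1$, for every $j$. We also keep $X$ close to $Y$ in $C^2$, so that it has at most four singular points.

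Define $M_n/M_{n-1}=b_j$ for $k_{j-1}<n\le k_j$. For these $n$ we have $a_j\le R(n)\le b_j$. So $M$ is a quasianalytic weight and $X$ is of class $C^M$. Restricted $C^M$ functions generate a polynomially bounded o-minimal structure \cite{RSW}. It defines the restriction of $X$ to a slightly smaller polygonal annulus containing $A_0$. \hfill$\Box$

\section{Prospects}

Theorems~A and C do not determine the exact set of weights for which finiteness holds, and we do not claim that \eqref{e:tame} is necessary. We have not treated non-isolated singular points. Our results also concern individual fields: it remains to be seen whether the number of limit cycles is bounded in compact finite-parameter families of a tame class.

\section{Appendix}

\subsection{Proofs of Lemmas~\ref{l:PL}--\ref{l:newton}}

\begin{proof}[Proof of Lemma~\ref{l:PL}]
The Cauchy transform of $e^{Bz}\db G$ over $\mathbb H$ is bounded by an absolute constant. Subtract it from $e^{Bz}G$. The result is holomorphic, of exponential type, bounded on $\mathbb R_+$, and bounded by an absolute constant on $i\mathbb R$. Apply the Phragm\'en--Lindel\"of principle in each quadrant, and then in $\mathbb H$.
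\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:prop}]
Let $\varpi$ be the harmonic measure of the slit $[T,T+1]$ in $Q$. By Hopf's lemma, $\varpi\ge c\sin\frac23(\im z+\frac\pi4)$ on $\re z=T-1$, with $c$ independent of $T$. Comparison with $\sinh\frac23(\re z+1)\sin\frac23(\im z+\frac\pi4)$ gives $\varpi(0)\ge ce^{-2T/3}$. Fix $T$ so that $K\varpi(0)\ge3$.

Subtracting a Cauchy transform makes $G$ holomorphic and changes it by $O(e^{-KL})$. If $|G|<e^{-KL}$ on the slit, the two-constants theorem gives $|G(0)|=O(e^{-2L})$. This is impossible for large $L$.
\end{proof}

From now on $\chi$ is a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{proof}[Proof of Lemma~\ref{l:newton}]
By \eqref{e:E}, $\db f=O(\exp(-e^{\re\eta}))$ on $\Omega$. For large $b$, the map $\eta=b+z+(1+z)^{1/4}$ sends $\mathbb H$ into $\Omega$. Its image contains all large $\eta$ with $\re\eta\ge\max(|\eta|^{1/3},3b)$, and there $\re z\ge\frac12\re\eta$. Lemma~\ref{l:PL}, applied to the remainders, extends the expansion of $f$ to this region. If the $p_\nu$ are constant, take $\tilde f=f(\eta)$.

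Otherwise we use Newton interpolation, as is done for iterates in \cite{GV}. Let $\nabla f(\eta)=f(\eta+2\pi iq)-f(\eta)$. The operator $\nabla^m$ kills the terms with $\deg p_\nu<m$. So $\nabla^mf=O(e^{-2c_1m\eta})$ on the real axis, with $0<c_1<1/2$ independent of $m$. Take $b=C_1\log(m+2)$, with $C_1$ so large that the $m$ translates of the image also lie in $\Omega$. Lemma~\ref{l:PL} gives
$$|\nabla^mf(\eta)|\le C2^me^{-c_1m\re\eta}\quad\text{for }\re\eta\ge\max\big(|\eta|^{1/3},3C_1\log(m+2)\big),$$
and likewise for $f'$. With $c_2=1/(4C_1)$, put
$$\tilde f(\zeta,\eta)=\sum_{m\ge0}\chi\big(me^{-c_2\re\eta}\big)\binom{(\zeta-\eta)/2\pi iq}{m}\nabla^mf(\eta).$$
The binomial coefficient is at most $|\eta|^{2m}$, so the terms decrease geometrically. The contributions to $\db\tilde f$ of the cutoff and of $\db f$ are $O(\exp(-e^{c_2\re\eta}))$. To a given order only finitely many $m$ matter, and Newton's formula for the polynomials $p_\nu$ gives the expansion.
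\end{proof}

\subsection{Approximation and gluing}

The parameter $d$ runs over small negative powers of $2$.

\begin{lem}\label{l:approx}
Let $g$ be real and of class $C^M$ near a compact box. Then $g$ is the limit of real functions $g_d$, holomorphic on the complex $d$-neighborhood of the box, such that there $g_d=O(1)$ and $g_d-g_{2d}=\E(d)$, with derivatives.
\end{lem}

\begin{proof}
Rescale a slightly larger box to $[-1,1]^m$, and write $g(\cos\theta_1,\dots,\cos\theta_m)=\sum c_\nu e^{i\nu\theta}$. The $d$-neighborhood is covered by $|\im\theta|\le A_1d$. Integration by parts gives $|c_\nu|\le Ce^{-\omega}$, where
$$e^{-\omega}=e^{-1}\inf_{n\ge0}M_n(An/|\nu|)^n.$$
Thus $\omega\ge1$ and $\sum|\nu|^Ne^{-\omega/4}<\infty$. Let $g_d$ be the sum over the frequencies with $\omega\ge2A_1d|\nu|$, including $\nu=0$. Its terms are $O(e^{-\omega/2})$ on the strip. It is even in each $\theta_l$, so it is a function of the original variables.

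A frequency of $g_d-g_{2d}$ satisfies $\omega<4A_1d|\nu|$. Hence $e^{-\omega}\le(CdR(n)n/\omega)^n$ for all $n\geq1$. For $n\le\lceil\omega\rceil$ this gives $e^{-\omega}\le M_n(2Cd)^n$. The case $n=\lceil\omega\rceil$ also shows that $2eCdR(n)\ge1$ for all larger $n$. So $e^{-\omega}\le E(2eCd)$, and summation gives the lemma.
\end{proof}

We pass back from holomorphic approximations to one smooth function as follows. Let $f_d$ be uniformly bounded and holomorphic on $\{\mathsf d<d\}$, where $\mathsf d\ge0$ is a function specified in each case, and suppose that $f_d-f_{2d}=\E(d)$. Put
\begin{equation}\label{e:glue}
f=f_{d_0}+\sum_{d<d_0}\chi(4\mathsf d/d)(f_d-f_{2d}).
\end{equation}
Only terms with $d\le4\mathsf d$ contribute to $\db f$, so $\db f=\E(\mathsf d)$. Moreover $f-f_d=\E(d)$ where $\mathsf d\le d/4$. These estimates hold with derivatives whenever Cauchy's inequalities and the cutoffs cost powers of $1/d$, since $\E(d)$ absorbs such factors.

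Finally, stable, unstable and strong stable manifolds of $C^M$ fields are $C^M$. Indeed, Irwin's proof \cite{Ir} obtains them by the implicit function theorem in a Banach space of exponentially decaying paths. Composition with the field is a $C^M$ map of that space, and the inverse function theorem holds for such maps \cite{Ya}.

\subsection{Proof of Proposition~\ref{p:saddle}}

A regular transition is $zg(z)$ with $g\in C^M$ and $g(0)>0$. Apply Lemma~\ref{l:approx} to $g$, and then \eqref{e:glue} with $\mathsf d=|\im\zeta|e^{-\re\zeta/2}$.

At a saddle, straighten the separatrices, divide by a unit and rescale. The field becomes $x\partial_x-y(\lambda+a(x,y))\partial_y$, with $a(0)=0$ and $a$ small in $C^1$ on $[-2,2]^2$. We consider the transition from $\{y=1\}$ to $\{x=1\}$. Its expansion on the real axis is the classical Dulac series of a smooth saddle \cite{Il85,Ro}. It has no logarithms if $\lambda$ is irrational, and has the second form in the definition of a saddle function if $\lambda$ is rational.

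Replace $a$ by $a_d-a_d(0)$, again denoted $a_d$. With $x=e^{-p}$ and $y=e^{-q}$, the leaves satisfy $dq=-(\lambda+a_d)\,dp$. Starting at $(p,q)=(\zeta,0)$, follow the leaf in three phases:
\begin{enumerate}
\item increase $q$ through real values to $\frac\lambda2\re\zeta$;
\item move $p$ vertically to the real axis;
\item decrease $p$ through real values to $0$.
\end{enumerate}
Let $c$ be small and $\zeta\in\Omega$. As long as the path stays in the domain of $a_d$, we have
$$|a_d|\le C(|x|+|y|),\qquad|\im a_d|\le C\big(|x||\im p|+|y||\im q|\big).$$
Each of $x,y$ has modulus at most $e^{-3c\re\zeta}$ in the phases where it is not real, and $\int(|x|+|y|)|dp|$ is bounded. Gronwall's lemma gives
$$\lambda p+q=\lambda\zeta+O(1),\qquad|\im p|+|\im q|\le C|\im\zeta|.$$
Hence $(x,y)$ stays within $\mathsf d/2$ of the real box, where $\mathsf d=|\im\zeta|e^{-2c\re\zeta}$. If $\mathsf d<d$, the path therefore exists to its end. The final value of $q$ is $\lambda\zeta+f_d(\zeta)$, with $f_d$ holomorphic, real on the real axis and uniformly bounded.

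The same holds for every convex combination of $a_d$ and $a_{2d}$. Their difference is $\E(d)(|x|+|y|)$. So the variational equation along the path gives $f_d-f_{2d}=\E(d)$. On the real axis, $\lambda\zeta+f_d$ converges to the transition of the given field. Apply \eqref{e:glue}, subtract the constant term, and shrink $\Omega$. \hfill$\Box$

\subsection{Proof of Proposition~\ref{p:sn}}\

\emph{Step 1. Preparation.} Let $k+1$ be the multiplicity and $n=4k+1$. Reverse time if necessary, and straighten the strong stable manifold to $\{x=0\}$. Subtract from $y$ a jet of the center manifold and divide by a unit, so that $\dot y=-y+O(x^n)$. Successive substitutions $x\mapsto x\exp(x^lg_l(y))$, $0\le l\le n-2$, remove the dependence on $y$ from the coefficients of $\dot x$. Each $g_l$ is obtained by a division by $y$ and an integration, so it is $C^M$. After reflections and rescaling,
$$\dot x=\alpha(x)+x^na(x,y),\qquad\dot y=-y+x^nb(x,y),\qquad|y|\le2.$$
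Here $\alpha=x^{k+1}/k+\cdots$ is a polynomial, $a,b\in C^M$, and the transition takes place in $x>0$, above the center manifold. Let $\Psi'=-1/\alpha$ and $w=\Psi(x)$. Then $\Phi$ is the flow of $-\alpha\partial_x$.

Replace $a,b$ by $a_d,b_d$. Constants below do not depend on $d$.

\smallskip
\emph{Step 2. The transition.} The leaves satisfy $dy/dw=y+B(w,y)$, with $B=O(|w|^{-3})$, with derivatives. In the sector $|\arg w|\le\pi/3$ we have $|\im x|\asymp|\im w|(\re w)^{-1-1/k}$. Let $\mathsf d$ be a large multiple of the last expression, and fix a large $w_1>0$. On the part of the sector where $\re w\ge w_1$ and $\mathsf d<d$, the contraction principle solves
$$y_c(w)=-\int_0^\infty e^{-v}B\big(w+v,y_c(w+v)\big)\,dv,$$
with $|y_c|\le C|w|^{-3}$ and $|\im y_c|\le C|w|^{-3}|\im w|$. This is the center manifold. Put $q=-\log(y-y_c)$. Then $dq=-(1+A)\,dw$, where $A$ is real for real arguments, and $A$ and its first derivatives in $(w,y)$ are $O(|w|^{-3})$.

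Start at $w=w_0$, $y=1$, with $w_0$ large and in a narrow sector. Follow three phases as for a saddle: increase $q$ by $\frac12\re w_0$, move $w$ vertically to the real axis, and decrease $w$ to $w_1$. Since $\int|w|^{-3}|dw|$ is small, we get $w+q=w_0+O(1)$ and $|\im w|+|\im q|\le C|\im w_0|$. In the first two phases $\re w\ge\frac13\re w_0$, and in the last two $\re q\ge\frac13\re w_0$. So $(x,y)$ stays within $C\mathsf d(w_0)$ of the real box.

After increasing the constant in $\mathsf d$, the final value of $q$ is therefore a holomorphic function $\eta_d(w_0)=w_0+O(1)$ on $\{\mathsf d<d\}$. By the variational equation its derivative is close to $1$. So it has an inverse on a domain of the same form. Let $S_d(x)$ be the value at $\Psi(x)$ of $\eta_d-\mathrm{id}$ or of $\eta_d^{-1}-\mathrm{id}$, according to the direction of the transition.

\smallskip
\emph{Step 3. Fatou coordinates.} Let $h$ be the holonomy of $\{x=0\}$ along the loop which runs from $y=1$ to $y=d/2$, once around the origin, and back. Along it, $dw=(1+O(d^{-1}|w|^{-3}))\,dy/y$. So $h$ is holomorphic for $|x|\le d^2$, and
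$$\Psi\circ h=\Psi+2\pi i+\beta,\qquad\beta=O(|w|^{-2}).$$
Cover $0<|x|\le d^3$ by the $2k$ sectors in which $\arg w$ is within $11\pi/12$ of a direction $\pi/2+l\pi$. On each, one of the series $\sum_{m\ge0}\beta\circ h^m$ and $-\sum_{m\ge1}\beta\circ h^{-m}$ converges to a function $\phi_{d,l}=O(1/|w|)$. Then $\Psi+\phi_{d,l}$ conjugates $h$ to the translation by $2\pi i$.

Two consecutive coordinates extend to a common half-plane $\pm\re w\ge Cd^{-3k}$. Their difference is $h$-invariant, bounded, and tends to $0$. It is thus a holomorphic function of $\exp(\mp(\Psi+\phi_{d,l}))$ vanishing at $0$. By Schwarz's lemma, it is $O(e^{-c|w|})$ on the overlap of the sectors for $|x|\le d^4$. A fixed angular partition of unity joins the $\phi_{d,l}$ into a function $\phi_d$ on $|x|\le d^4$. It satisfies $\db\phi_d=O(e^{-c|w|})$, and equals $\phi_{d,0}$ on the good sector.

The points $(x,1)$ and $(h(x),1)$ lie on the same leaf. Their paths from Step~2 are joined inside $|y|<d$, where the leaf is a graph over the $q$-plane, and the loop changes $q$ by $-2\pi i$. Hence $\eta_d\circ h=\eta_d+2\pi i$. So, with $w^+=w+\phi_d(x)$, the bounded function $\eta_d-w^+$ is $2\pi i$-periodic in $w^+$. This gives
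$$\eta_d=w^++\gamma_d(e^{-w^+}),$$
where $\gamma_d$ is holomorphic and bounded for $|y|<\exp(-d^{-5k})$. This is \eqref{e:split} for $S_d$, with $\gamma_1=0$, $\gamma_2=\gamma_d$ and no error.

For the inverse direction write instead $w^+=\eta_d+\gamma_d(e^{-\eta_d})$ and $w=w^++\phi_d(\Psi^{-1}(w^+))$. Now $\phi_d$ is built in the same way from the inverses of the sectorial coordinates, which satisfy the same estimates on slightly smaller sectors. This is \eqref{e:split} with $\gamma_1=\gamma_d$ and $\gamma_2=0$.

\smallskip
\emph{Step 4. Gluing.} Steps 2 and 3 apply to convex combinations of $(a_d,b_d)$ and $(a_{2d},b_{2d})$. The derivatives of $B$ and $\beta$ with respect to the parameter of the combination are $\E(d)|w|^{-3}$ and $\E(d)|w|^{-2}$. Differentiating the integral equation, the equation of the leaves and the series of Step~3 shows that $S_d-S_{2d}$, $\phi_d-\phi_{2d}$ and $\gamma_d-\gamma_{2d}$ are $\E(d)$. A geometric mean of two bounds then gives $\db(\phi_d-\phi_{2d})=\E(d)e^{-c|w|}$.

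Glue the $S_d$ by \eqref{e:glue}. This gives (1). Glue the $\phi_d$ and the $\gamma_d$ in the same way, with the cutoffs $\chi(4|x|d^{-4})$ and $\chi(4|y|\exp d^{-5k})$. Derivatives cost at most $\exp(Cd^{-5k})$, which $\E(d)$ absorbs by \eqref{e:E}. This gives the bounds in (3). The glued functions are continuous at $0$, and their $\db$-derivatives are smooth and flat there. So they are smooth, by elliptic regularity.

Finally, given $x$, choose $d\asymp|x|^{1/10}$. At the points occurring in \eqref{e:split}, each glued function differs from its $d$-th approximation by $\E(d)=O(\exp(-|x|^{-N}))$, with derivatives. The approximations satisfy \eqref{e:split} exactly, so (2) follows. \hfill$\Box$

\begin{thebibliography}{99}
\bibitem{BM} E. Bierstone, P. Milman, \emph{Resolution of singularities in Denjoy--Carleman classes}, Selecta Math. 10 (2004), 1--28.
\bibitem{DS} A. Dolich, P. Speissegger, \emph{An ordered structure of rank two related to Dulac's problem}, Fund. Math. 198 (2008), 17--60.
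\bibitem{DMM} L. van den Dries, A. Macintyre, D. Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. 140 (1994), 183--205.
\bibitem{Du} H. Dulac, \emph{Sur les cycles limites}, Bull. Soc. Math. France 51 (1923), 45--188.
\bibitem{Dum} F. Dumortier, \emph{Singularities of vector fields on the plane}, J. Differential Equations 23 (1977), 53--106.
\bibitem{Dy} E. M. Dyn'kin, \emph{The pseudoanalytic extension}, J. Anal. Math. 60 (1993), 45--70.
\bibitem{Ec} J. \'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, 1992.
\bibitem{EMMR} J. \'Ecalle, J. Martinet, R. Moussu, J.-P. Ramis, \emph{Non-accumulation des cycles-limites I, II}, C. R. Acad. Sci. Paris 304 (1987).
\bibitem{GV} V. Gelfreich, A. Vieiro, \emph{Interpolating vector fields for near identity maps and averaging}, Nonlinearity 31 (2018), 4263--4289.
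\bibitem{Gu} A. Gulkanov, \emph{A solution of the Hilbert--Arnold problem}, arXiv:2612.11525.
\bibitem{Hi} M. W. Hirsch, \emph{Differential topology}, Springer, 1976.
\bibitem{Il85} Yu. Ilyashenko, \emph{Dulac's memoir ``On limit cycles'' and related problems of the local theory of differential equations}, Russian Math. Surveys 40:6 (1985), 1--49.
\bibitem{Il91} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.
\bibitem{IY} Yu. Ilyashenko, S. Yakovenko, \emph{Lectures on analytic differential equations}, Amer. Math. Soc., 2008.
\bibitem{Ir} M. C. Irwin, \emph{On the stable manifold theorem}, Bull. London Math. Soc. 2 (1970), 196--198.
\bibitem{KRS} T. Kaiser, J.-P. Rolin, P. Speissegger, \emph{Transition maps at non-resonant hyperbolic singularities are o-minimal}, J. Reine Angew. Math. 636 (2009), 1--45.
\bibitem{Ko} H. Komatsu, \emph{Ultradifferentiability of solutions of ordinary differential equations}, Proc. Japan Acad. Ser. A 56 (1980), 137--142.
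\bibitem{MaRa} B. Malgrange, J.-P. Ramis, \emph{Fonctions multisommables}, Ann. Inst. Fourier 42 (1992), 353--368.
\bibitem{Ma} S. Mandelbrojt, \emph{Sur les fonctions ind\'efiniment d\'erivables}, Acta Math. 72 (1940), 15--29.
\bibitem{MR1} P. Marde\v si\'c, M. Resman, \emph{Analytic moduli for parabolic Dulac germs}, Russian Math. Surveys 76 (2021), 389--460.
\bibitem{MR2} P. Marde\v si\'c, M. Resman, \emph{Realization of analytic moduli for parabolic Dulac germs}, arXiv:1910.06130.
\bibitem{OAI} OpenAI, \emph{Uniform bounds for planar polynomial limit cycles}, preprint, 2026, github.com/openai/math.
\bibitem{RSW} J.-P. Rolin, P. Speissegger, A. J. Wilkie, \emph{Quasianalytic Denjoy--Carleman classes and o-minimality}, J. Amer. Math. Soc. 16 (2003), 751--777.
\bibitem{Ro} R. Roussarie, \emph{Bifurcations of planar vector fields and Hilbert's sixteenth problem}, Birkh\"auser, 1998.
\bibitem{Ya} T. Yamanaka, \emph{Inverse map theorem in the ultra-$F$-differentiable class}, Proc. Japan Acad. Ser. A 65 (1989), 199--202.
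\bibitem{Ye} M. Yeung, \emph{Dulac's theorem revisited}, Qual. Theory Dyn. Syst. 24 (2025), article 57.
\end{thebibliography}

\end{document}
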